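# Meromorphic functions with arbitrarily many completely invariant domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture that a meromorphic function has at most two completely invariant Fatou components. Their number can be any integer greater than two, or infinite.

## 1. Introduction

Let $f\colon\mathbb C\to\widehat{\mathbb C}$ be meromorphic. A *completely invariant domain* of $f$ is a Fatou component $U$ with $f^{-1}(U)=U$. The functions $z^2$ and $\tan z$ each have two. A conjecture going back to Baker, Kotus and Lü [2, p. 608] states that there are never more than two; see also [3, §4.9] and [4]. The best previous results are as follows.

* The conjecture is classical for rational maps (Fatou, Brolin; see [4]).
* It holds for functions with finitely many singular values [2, Theorem 4.5]. If such a function has two completely invariant domains, then they fill the Fatou set (Cao and Wang [8]) and their common boundary in the sphere is a Jordan curve (Bergweiler and Eremenko [4]).
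* It holds for many functions with an omitted value (Nayak and Zheng [12]).
* Baker [1] claimed that a transcendental entire function has at most one such domain, but Duval found a gap in the proof. Rempe-Gillen and Sixsmith [14] then showed that $e^z+z$ and $\tan z+z$ admit infinitely many disjoint simply connected domains with connected preimages. This refutes a non-dynamical form of the conjecture, but does not produce invariant domains.

**Theorem 1.** *For every $\kappa\in\{3,4,\dots\}\cup\{\infty\}$ there is a transcendental meromorphic function with exactly $\kappa$ completely invariant domains. Each is the basin of an attracting fixed point.*

If there are at least two completely invariant domains, each is simply connected and has the Julia set as its boundary [2, Lemmas 4.2 and 4.3]. Our basins are therefore invariant Lakes of Wada; wandering ones were constructed in [11]. Theorem 1 also shows that two completely invariant domains need not fill the Fatou set, which answers [3, Question 14]. Our construction relies on poles, and we do not settle Baker's problem for entire functions.

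**Method.** We use the key idea of Martí-Pete, Rempe and Waterman [10], which builds on [6, 11]. The function is a limit of rational Runge approximants. Certain compact sets are kept wandering univalently, so that parts of them can be sent into an attracting basin at a later stage. Poles make this possible even when the approximation set separates the plane.

Our wandering compacta are *lanes*, which cross the disc on which the function is already essentially fixed. They allow a basin to return through that disc and join up with its preimages. The idea of joining preimages by a winding extension comes from [14].

**Conventions.** A *disc* is a closed Jordan domain in $\mathbb C$ with smooth boundary. Graphs are finite and have smooth edges. A *thin neighbourhood* of a union of discs and trees is a closed regular neighbourhood with smooth boundary and small, possibly varying, width. A compact set is *full* if its complement is connected. We use two standard facts; the second follows from Janiszewski's theorem.

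**(T1)** A domain stays connected when finitely many disjoint full continua contained in it are removed.

**(T2)** Let $A$ be full and $B$ a full continuum. If only finitely many components of $A$ meet $B$, and each does so in a connected set, then $A\cup B$ is full.

## 2. Two approximation lemmas

The first lemma is a standard $\bar\partial$-argument, as in [9].

**Lemma 2.** *Let $g$ be meromorphic near a compact set $A\subset\mathbb C$. Let $\Gamma$ be a finite union of disjoint smooth arcs that meet $A$ exactly in their endpoints. Extend $g$ to a smooth finite function along $\Gamma$, agreeing with the given function near the endpoints. Then there are a smooth extension $\tilde g$ to a neighbourhood of $A\cup\Gamma$ and, for small $\delta>0$, functions $u_\delta$ with $\|u_\delta\|_{C^1}=O(\delta^2)$, such that $\tilde g-u_\delta$ is meromorphic on a fixed neighbourhood of $A$ and on the $2\delta$-neighbourhood of $\Gamma$.*

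*Proof.* Choose the normal derivatives of $\tilde g$ so that $\bar\partial\tilde g$ vanishes to order four along $\Gamma$, keeping $\tilde g=g$ near $A$. Let $\chi_\delta$ equal $1$ on the $2\delta$-neighbourhood of $\Gamma$ and $0$ outside the $3\delta$-neighbourhood, with gradient $O(1/\delta)$. Then $\chi_\delta\bar\partial\tilde g$ has $C^1$-norm $O(\delta^3)$. Let $u_\delta$ be its convolution with $1/(\pi z)$. ∎

The approximation is in $C^1$. So if the extended $g$ is injective with non-zero derivative on a compact subset of $A\cup\Gamma$, then $\tilde g-u_\delta$ is univalent near that subset for small $\delta$.

Bishop and Lazebnik [5] proved versions of Runge's theorem with control of the critical values. We need a version that also controls preimages.

**Lemma 3.** *Let $K\subset\mathbb C$ be compact with finitely many complementary components, and let $g$ be meromorphic near $K$. Let $O\ni\infty$ be an open set containing $g(\partial K)$ and the values of $g$ at its critical points in $K$. Let $T_1,\dots,T_N$ be discs such that, for each $l$,*

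> (∗) *$\widehat{\mathbb C}\setminus K$ and the poles of $g$ in $K$ lie in one component of $\widehat{\mathbb C}\setminus(K\cap g^{-1}(T_l))$.*

*Then there are rational maps $f_m\to g$, uniformly near $K$, with $f_m(\infty)=\infty$ and $\deg f_m\to\infty$, such that all critical values of $f_m$ lie in $O$ and each $f_m^{-1}(T_l)$ is full.*

*Proof.* Choose a point $p_j$ in each component $C_j$ of $\widehat{\mathbb C}\setminus K$, one of them being $\infty$. By (∗), some connected finite union of paths $\Pi_l$ contains all $p_j$ and all poles in $K$, and avoids $K\cap g^{-1}(T_l)$. Take a small neighbourhood $U$ of $K$ that omits the $p_j$, such that $g(U\setminus K)\subset O\setminus\{\infty\}$ and $g(\Pi_l\cap U)\cap T_l=\emptyset$.

Hilbert's lemniscate theorem [13, Theorem 5.5.8] gives a rational function $h_j$ whose only pole is $p_j$, with $|h_j|<1$ outside $C_j$ and $|h_j|>1$ on $C_j\setminus U$. After rescaling, $h_j'\neq0$ where $|h_j|=1$. Put $L=\{\max_j|h_j|\le1\}$. Then $K\subset\operatorname{int}L$ and $L\subset U$, and the complementary components of $L$ are the sets $\{|h_j|>1\}$.

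By Runge's theorem on $L$ and a diagonal argument, we may assume that $g$ is rational, that its poles outside $K$ are among the $p_j$, and that the properties above hold on $L$. Set
$$f_m=g+\sum_j h_j^m .$$
Then $f_m\to g$ on $\operatorname{int}L$ and $f_m\to\infty$ outside $L$, locally uniformly. The order of the pole at $\infty$ tends to infinity.

*Critical values.* Suppose that, along a subsequence, critical points $z_m\to\zeta$ of $f_m$ satisfy $f_m(z_m)\to w\notin O$. Then $\zeta\in L$. If $\zeta\in\operatorname{int}L$, then $\zeta$ is a critical point of $g$ and $w=g(\zeta)\in O$. If $|h_j(\zeta)|=1$, the equation $f_m'(z_m)=0$ gives
$$h_j(z_m)^m=-\frac{(g'(z_m)+o(1))\,h_j(z_m)}{m\,h_j'(z_m)}\longrightarrow0,$$
so again $w=g(\zeta)\in O$. Both cases contradict $w\notin O$.

*Preimages.* Every component of $f_m^{-1}(\widehat{\mathbb C}\setminus T_l)$ contains a pole, so it suffices to join all poles within this set. We may assume that $\Pi_l$ meets $\partial L$ finitely often. We may also assume that near each such point $x$ it is the real axis in the coordinate $t=\log(h_j/h_j(x))$. Outside small squares $|\operatorname{Re}t|,|\operatorname{Im}t|\le\sigma$ about these points, $f_m(\Pi_l)$ avoids $T_l$ for large $m$.

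Choose a path from $g(x)$ to $\infty$ that avoids $T_l$ and is straight near both ends. Write it as $g(x)+e^{u(s)}$, $s\in\mathbb R$, with $\operatorname{Im}u$ bounded. Write $h_j(x)^m=e^{i\theta_m}$ with $|\theta_m|\le\pi$. For large $m$, a part of the curve $t=(u(s)-i\theta_m)/m$ crosses the square from left to right. On this part $f_m=g+e^{u(s)}+o(1)$, which avoids $T_l$ if $\sigma$ is small. On the left and right sides of the square, $f_m$ tends to $g$ and $\infty$ respectively. We can therefore reroute $\Pi_l$ along these sides and this curve. ∎

## 3. Configurations

A *configuration* consists of

* a rational map $R$ with $R(\infty)=\infty$;
* a round disc $\Delta=\{|w|\le r\}$, with exterior $E=\widehat{\mathbb C}\setminus\Delta$;
* discs $T_1,\dots,T_N$, with $N\ge1$, called *lakes*;
* finite unions of disjoint discs $S_1,\dots,S_n$, with $n\ge0$, called *lanes*.

The lakes and lanes are pairwise disjoint, and their boundaries are transverse to $\partial\Delta$. A lane contained in $E$ is *terminal*. The components of $\Delta\setminus\bigcup S_j$ are *cells*. Let $O$ be the union of $E$ and the interiors of all lakes and lanes. We require the following.

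**(C1)** Each lake meets $\partial\Delta$ in exactly one arc. Each component of a lane meets $E$. The complement in $E$ of the lakes and lanes is connected.

**(C2)** No cell meets two lakes.

**(C3)** $R(T_l)\subset\operatorname{int}T_l$ for all $l$. If $S_j$ is not terminal, then $j<n$, the map $R$ is univalent near $S_j$, and $R(S_j)\subset\operatorname{int}S_{j+1}$.

**(C4)** $R(\partial\Delta)\subset(E\setminus\{\infty\})\cup\bigcup\operatorname{int}T_l$. The curve $R|_{\partial\Delta}$ meets each $\partial T_l$ exactly twice, transversally.

**(C5)** All critical values of $R$ lie in $O$.

**(C6)** Each $R^{-1}(T_l)$ is full.

These conditions persist under small perturbations of $R$ among maps of the same degree that fix $\infty$. For (C6), use paths joining the poles.

An example with no lanes is
$$R(w)=1-(w-1)^2=w(2-w),\qquad r=1,\qquad T_1=\{|w-1|\le\tfrac12\}.\tag{1}$$

Let $z\in\Delta$ with $R(z)\in\operatorname{int}T_i$. By (C3), $z$ lies in a cell. We call $z$ *isolated* if this cell meets no lake. We call $z$ *linked* if some path in $\Delta$ from $z$ to $T_i$ is mapped by $R$ into $\operatorname{int}T_i$.

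**Proposition 4.** *Given a configuration and $\varepsilon>0$, there is a configuration, marked by primes, with the following properties. We have $r'\ge r+1$ and $T_l\subset T_l'\cap\Delta'$. The spherical distance between $R'$ and $R$ is less than $\varepsilon$ on $\Delta\cup\bigcup T_l$. Moreover,*
$$R'(\partial\Delta')\subset\bigcup\operatorname{int}T_l'\cup\{|w|>e^{r'}\}.\tag{2}$$
*We can also achieve any one of the following, where $z\in\Delta$ is a given point with $R(z)\in\operatorname{int}T_i$.*

* **(Grow)** *$N'=N$ or $N'=N+1$, as we please.*
* **(Isolate)** *If $z$ is not isolated, it becomes isolated or linked, and $N'=N$.*
* **(Link)** *If $z$ is isolated, it becomes linked, and $N'=N$.*

## 4. Proof of Proposition 4

We first draw the new lakes and lanes as trees (Steps 1–5), and then construct the map (Steps 6–8). Each of the finitely many approximations is taken so close that all open conditions already obtained persist.

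### Step 1. Preparation

Apply Lemma 3 to $g=R$ on a very large round disc. This gives configurations with the same lakes and lanes whose maps converge to $R$ near $\Delta$ and have degrees tending to infinity. The number $b$ of poles in $\Delta$ stays bounded. So does the degree $k$ on any component of the preimage of a lake that is contained in $\Delta$. We may therefore assume that, for all such components,
$$d:=\deg R>kb.\tag{3}$$
After a perturbation, $\infty$ is not a critical value, and no critical value lies on the boundary of a lake or lane. Surround each critical value outside the lakes and lanes by a tiny new terminal lane.

Let $P$ be the smallest set that contains the critical values outside the lakes and is invariant under the maps $R|_{S_j}$, for non-terminal $S_j$, and under their inverses. It is a finite union of disjoint finite orbits. After moving the lanes slightly, $P\subset\bigcup\operatorname{int}S_j$.

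In cases (Isolate) and (Link), let $\tilde T$ be the component of $R^{-1}(T_i)$ containing $z$. It is a disc by (C6). By (C4), $\partial\Delta\cap R^{-1}(T_i)$ is a single arc, which contains $\partial\Delta\cap T_i$.

If $\tilde T\supset T_i$, then $z$ is already linked: travel in $\operatorname{int}\tilde T$ to this arc, and then along it. We then proceed as in (Grow) with $N'=N$. So we may assume that $\tilde T\cap T_i=\emptyset$. Then $\tilde T\subset\operatorname{int}\Delta$. Let $k$ be the degree of $R$ on $\tilde T$, and let $D$ be the cell of $z$. In case (Isolate), let $T_{l_0}$ be the lake that meets $D$.

### Step 2. The free domain

Choose $\eta>0$ with
$$R(\partial\Delta)\setminus\bigcup\operatorname{int}T_l\subset\{|w|>r+4\eta\}.$$
In cases (Isolate) and (Link), let $I$ range over the component arcs of $(D\cap\partial\Delta)\setminus\bigcup T_l$. Attach a thin closed lens $H_I\subset\{|w|<r+\eta\}$ to the outside of $\Delta$ along $I$. It meets lakes and lanes only at the ends of $I$.

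The set $\beta=\bigcup_jR(\partial S_j\cap\Delta)$ is a finite union of disjoint arcs inside the lanes. Put
$$G=\Big(E\cup\bigcup\operatorname{int}S_j\Big)\setminus\Big(\beta\cup\bigcup T_l\cup\bigcup H_I\Big),\qquad G_j=G\setminus(S_1\cup\dots\cup S_j).$$
These sets are domains by (C1) and (T1), and $P\subset G$. The complementary components of $G$ are the arcs of $\beta$ and the closed cells together with their attached lakes and lenses. Each is a full continuum and, by (C2), contains at most one lake. Let $F_l$ be the one containing $T_l$.

**Claim.** *In cases (Isolate) and (Link), there is a simple arc $\alpha_i$ from a point $u\in\partial T_i\cap E$ to $\infty$, otherwise lying in $G\setminus P$, whose $k$ lifts starting on $\partial\tilde T$ all end outside $\Delta$.*

*Proof.* Over $\Sigma=\widehat{\mathbb C}\setminus(P\cup\bigcup\operatorname{int}T_l)$, the map $R$ is a covering of degree $d$. It is connected by (C6), so its monodromy group is transitive. Fix a path from $u$ to $\infty$ and precede it by loops at $u$. Averaged over the monodromy group, the number of our $k$ lifts that end in $\Delta$ is $kb/d$, which is less than $1$ by (3). Hence some homotopy class of paths in $\Sigma$ has no such lift.

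By the description of $\widehat{\mathbb C}\setminus G$, this class has a representative in $G\setminus P$. We may assume that it has finitely many transverse double points and reaches $\infty$ only at its end. Consider its last passage through a double point. Push the other strand along the remainder of the path and across $\infty$. This homotopy removes one double point. Repeating it gives a simple arc. ∎

Join every other lake (every lake, in case (Grow)) to $\infty$ by an arc $\alpha_l$ in $G\setminus P$. Take these arcs radial near $\infty$ and disjoint in $\mathbb C$. Choose $r'\ge r+1$ so that $\operatorname{int}\Delta'$ contains the lakes, the lanes, the lenses, $R(\partial\Delta)$ and all of each $\alpha_l$ except a radial ray.

Put $\rho=e^{r'}+1$. An arc *runs out* if it ends by crossing $\partial\Delta'$ and following a radius to $|w|=\rho$. Truncate the $\alpha_l$ so that they run out.

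### Step 3. The initial drawing

The *drawing* consists of disjoint *pieces*, arranged in finite sequences called *chains*. We write $X^+$ for the successor of a piece $X$. Each piece is a tree, except that the first piece of a chain may be a forest. Pieces lie in $G$, apart from endpoints on lakes or lenses, and they leave $\Delta'$ only by running out. Initially the chains are as follows.

1. **Lake chains.** The $l$-th chain has the single piece $\alpha_l$. In case (Link), we attach to $\alpha_i$ a tree with one endpoint on the outer boundary of each $H_I$.

2. **Critical chains.** For each $p\in P$, draw an arc that starts at $p$ and runs out. The arcs belonging to one orbit form a chain, in the order of that orbit.

3. **The separating chain**, in case (Isolate) only. Let the disc $\Lambda$ be a thin neighbourhood of $F_i\cup\alpha_i$. The *fence* is the arc $\partial\Lambda\cap\Delta'$ with both ends run out. From the outer boundary of each $H_I$, draw two *corridors*: arcs that follow $F_{l_0}\cup\alpha_{l_0}$ closely and run out. They lie inside $\Lambda$ if $l_0=i$ and outside it otherwise. The first piece of this chain is the union of the corridors, and the second is the fence.

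4. **The guard chain.** Let $Z_l$ be the union of $T_l$, the closed cell meeting it, and the pieces of the $l$-th lake chain. Let the disc $V_l$ be a thin neighbourhood of $Z_l$, of width less than $\eta$. The *guard* of lake $l$ is the arc $\partial V_l\cap\Delta'$ with both ends run out. The first piece of this chain is the union of the guards. Since $Z_l$ will change, we choose $V_l$ gradually during Step 4.

The $\alpha_l$ and the critical arcs do not disconnect $G\cap\operatorname{int}\Delta'$. Drawing these first, we can therefore make all pieces disjoint.

We always draw and move arcs in general position with respect to the curves $\partial S_j$, $R(\partial\Delta)$ and $R^{-s}(\partial\Delta)$ for $0\le s\le n$. Their forward images along the lanes are then also transverse to $\partial\Delta$.

### Step 4. Making the drawing forward invariant

We modify the drawing so that
$$R(X\cap S_j)\subset X^+\quad\text{for every piece $X$ and every non-terminal lane }S_j.\tag{4}$$
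For the last piece of a chain, (4) means that it meets no non-terminal lane.

Treat the non-terminal lanes $S_j$ in increasing order of $j$. At stage $j$, first fix the sets $V_l\cap S_j$, so thin that they avoid each other and the pieces of all other chains. From now on, nothing changes in $S_1\cup\dots\cup S_j$.

Next append a new piece, avoiding all lanes, to each chain. For the $l$-th lake chain it is a short arc issuing from $\partial T_l\cap E$. For any other chain it is an arc that starts just inside $\partial\Delta'$ and runs out.

Every piece $X$ that meets $S_j$ now has a successor. Since $R$ is injective on $S_j$, the sets $Y_X=R(X\cap S_j)$ are disjoint forests in $G_j\cap\operatorname{int}S_{j+1}$. Choose a free endpoint $x_X$ of $X^+$ as follows.

* If $X$ contains a point $p\in P\cap S_j$, take $x_X=R(p)$. This is the only point of $P$ in $Y_X$.
* Otherwise $Y_X\cap P=\emptyset$. Add a short spur to $X^+$ in $G_j\cap\operatorname{int}\Delta'$, outside the lanes, and let $x_X$ be its tip.

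By (T1), we can join the components of each $Y_X\cup\{x_X\}$ one at a time. This gives disjoint discs $W_X\subset G_j\cap\operatorname{int}\Delta'$ with
$$Y_X\cup\{x_X\}\subset\operatorname{int}W_X,\qquad W_X\cap P\subset\{x_X\}.$$
Expand a tiny disc about $x_X$ onto $W_X$, by an isotopy that fixes $x_X$ and is supported in a slightly larger disc than $W_X$. Apply these isotopies to the drawing and to $\Lambda$. The drawing now meets $W_X$ in a single arc of $X^+$, from $x_X$ to $\partial W_X$. Replace this arc by a tree in $W_X$ that contains $Y_X\cup\{x_X\}$ and has the same endpoint on $\partial W_X$.

This achieves (4) for $S_j$. Later stages change nothing in $S_j\cup S_{j+1}$, so (4) persists. After the last stage, complete the thin neighbourhoods $V_l$.

All isotopies were supported in $G\cap\operatorname{int}\Delta'$ and fixed $P$. Consequently:

* the Claim still holds for $\alpha_i$, continued radially to $\infty$;
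* $\Lambda$ contains $T_i$, meets no other lake, and contains no critical value outside $T_i$;
* the points of $P$ still lie on the critical chains.

### Step 5. The crosscut and the link

*Case (Isolate).* Let $\Omega$ be the component of $R^{-1}(\Lambda)$ containing $z$. There are no critical values in $\Lambda\setminus\operatorname{int}T_i$. Hence $\Omega$ is a disc, mapped with degree $k$, and $\Omega\cap R^{-1}(T_i)=\tilde T$. In particular, $\Omega$ meets no lake.

Every component of $\Omega\cap R^{-1}(\Lambda\setminus\operatorname{int}\Delta')$ meets one of the $k$ lifts in the Claim. It is therefore joined to a pole outside $\Delta$ within $R^{-1}(\widehat{\mathbb C}\setminus\operatorname{int}\Delta')$. The latter set misses $\partial\Delta$, so the component lies outside $\Delta$. Thus $\partial\Omega\cap\Delta$ consists of finitely many crosscuts of $\Delta$, each mapped injectively into the fence.

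One of these crosscuts, $c$, separates $z$ from $T_{l_0}\cap\Delta$. It must meet $D$. Since the fence avoids $\beta$, the crosscut $c$ avoids every $\partial S_j$. So $c\subset D$, and its ends lie on arcs $I$.

Continue both ends of $c$ through the lenses to two corridors, crossing $\partial V_{l_0}$ once each. The resulting arc $X^*$ runs out at both ends. It replaces the first piece of the separating chain. Delete the part of the guard of lake $l_0$ between the two crossings, together with small neighbourhoods of the crossings. The crosscut $X^*\cap\Delta'$ separates $z$ from $T_{l_0}$ in $\Delta'$, because a generic path between them in $D$ crosses it an odd number of times.

*Case (Link).* Travel in $\operatorname{int}\tilde T$ from $z$ to a preimage of $u$. Then follow the lift of $\alpha_i$ to its first point $q$ on $\partial\Delta$. This path $\gamma$ satisfies $R(\gamma)\subset\operatorname{int}T_i\cup\alpha_i$. That set avoids $\beta$, so $\gamma\subset D$ and $q$ lies on some arc $I$. Join $q$ to the first piece of the $i$-th lake chain by an arc $e\subset H_I$ that crosses $\partial V_i$ once. Delete a short arc of the guard at the crossing.

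In both cases (4) persists, and every remaining component of a guard runs out. All deleted parts lie in $\{|w|<r+2\eta\}$.

The paths $c$ and $\gamma$ are stable. Indeed, $R$ has no critical points over the fence or over $\alpha_i$, and both paths meet $\partial\Delta$ transversally. So every map close enough to $R$ near $\Delta$ has nearby paths with the same mapping properties.

### Step 6. The new lakes and lanes

For $j=n,\dots,1$, choose thin neighbourhoods $B_j(X)$ of the sets $X\cap S_j$ such that
$$R(B_j(X))\subset\operatorname{int}B_{j+1}(X^+)\quad\text{whenever $S_j$ is non-terminal}.$$
This is possible by (4). Put $\hat X=X\cup\bigcup_jB_j(X)$.

Let the disc $T_l^*\subset\operatorname{int}V_l$ be a thin neighbourhood of the union of $T_l$ and the sets $\hat X$ of its chain. It contains no critical values outside $T_l$, so $R^{-1}(T_l^*)$ is full. Also, by Step 4, $R$ maps all of $\partial V_l\cap\Delta$ into the second piece of the guard chain, which avoids $T_l^*$. Therefore
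$$A_l:=\Delta\cap R^{-1}(T_l^*)\ \text{ is full and disjoint from }\partial V_l.\tag{5}$$

We now build a function $g$ by repeated use of Lemma 2. We start with $g=R$ near $\Delta$, near the lakes, and near the sets $B_j(X)$ with $S_j$ non-terminal. Each chain is treated from its last piece to its first.

*Chains other than lake chains.* For each such chain, choose a separate disc in $\{|w|>\rho+1\}$. It will be a terminal lane, and it is the *target* of the last piece. The target of any other piece $X$ is the lane already built around $\hat X^+$.

Let $S$ be the target of $X$. The function $g$ already maps the sets $B_j(X)$, for non-terminal $S_j$, univalently to disjoint subsets of $\operatorname{int}S$. If $X=X^*$, first replace $c$ by the corresponding crosscut for the current $g$, adjusting the adjoining arcs. Then $g$ also embeds $c$ in the fence, away from those images.

On the remaining sets $B_j(X)$, near the remaining vertices, and near $X\cap\partial\Delta'$, define $g$ by affine maps with small disjoint images in $\operatorname{int}S$. Place the images of $X\cap\partial\Delta'$ in $\{|w|>e^{r'}\}$. Since $X$ is a forest, (T1) lets us extend $g$ along the remaining arcs, one at a time, to an embedding of $\hat X$ in $\operatorname{int}S$ with non-zero derivative.

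Apply Lemma 2. A sufficiently thin neighbourhood of $\hat X$ is now mapped univalently into $\operatorname{int}S$, and its intersection with $\partial\Delta'$ is mapped into $\{|w|>e^{r'}\}$. This neighbourhood is a new lane.

*Lake chains.* Start with $T=T_l$. Given the next piece $X$, extend $g$ over $\hat X$ with values in $\operatorname{int}T$, and apply Lemma 2. Then enlarge $T$ by a thin neighbourhood of $\hat X$. The inclusion $g(T)\subset\operatorname{int}T$ persists. The final disc is $T_l'$.

We keep $T_l'$ inside a fixed compact subset of $\operatorname{int}T_l^*$. Since $g$ is close to $R$ on $\Delta$,
$$\Delta\cap T_l'\subset\Delta\cap g^{-1}(T_l')\subset A_l.\tag{6}$$
By transversality and thinness,
$$\text{each component of }V_l\cap\Delta\text{ contains exactly one component of }T_l'\cap\Delta.\tag{7}$$

If an extra lake is wanted, let $T'_{N+1}$ be a thin neighbourhood of a new arc that starts just inside $\partial\Delta'$ and runs out. Let $g$ be constant near it, with value in its interior.

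In case (Link), adjust $\gamma$ and $e$ to the current $g$, so that $g(\gamma)\subset\operatorname{int}T_i'$. End $e$ at $\partial T_i'$. Extend $g$ along $e$ with values in $\operatorname{int}T_i'$, and apply Lemma 2.

*The circle $\partial\Delta'$.* Extend $g$ along each arc of $\partial\Delta'$ between the new lakes and lanes, with finite values in the right-hand side of (2). From an endpoint on $T_l'$, the values travel inside $T_l'$ to $\{|w|>e^{r'}\}$ and there leave $T_l'$ transversally. Apart from this, they avoid the lakes. Apply Lemma 2.

List the new lanes chain by chain, each chain followed by its terminal disc. Then (C1), (C3), (C4) and (2) hold for $g$ and the primed sets.

All but at most one of the lakes have an uncut guard, which separates that lake from all the others in $\Delta'$. This gives (C2). In case (Isolate), these guards and $X^*$ separate $z$ from every lake. In case (Link), the path $\gamma\cup e$ links $z$.

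It remains to replace $g$ by a rational map satisfying (C5) and (C6).

### Step 7. The first rational approximation

Define $O'$ from the primed sets as in Section 3. It is connected. Lemma 3 creates critical values near $g(\partial\Delta)$, and this curve need not lie in $O'$. We first gain control of $g$ near the part that does not.

After slightly adjusting the boundaries of the new lakes and lanes, $g(\partial\Delta)\setminus O'$ is a finite graph in $\{r+3\eta<|w|<r'\}$ that meets those boundaries transversally.

Every point $x$ of this graph outside the lakes can be joined to a new lane by a path in $\{r+2\eta<|w|<r'\}$ that avoids the lakes. If $x\in V_l$, use a path of diameter less than $\eta$ to $\partial V_l$. Otherwise travel in this annulus, avoiding $T'_{N+1}$ if it exists, until some $\partial V_l$ is first reached. In either case the point reached lies on an undeleted part of a guard.

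Add finitely many such paths, stopped at the first lane they meet. We obtain a graph $\Gamma$ such that each component of $\Gamma\setminus\bigcup T_l'$ meets a new lane.

Extend $g$ along $\Gamma$ with finite values in $O'$, taking it constant near the new vertices. Arrange that each edge contains a point mapped outside all lakes. Apply Lemma 2, and let $Q$ be the open $\delta$-neighbourhood of $\Gamma$. For small $\delta$:

* $g$ is holomorphic near $\overline Q$, and $g(\overline Q)\subset O'$;
* each component of $Q\setminus\bigcup T_l'$ meets a new lane;
* $g(\partial\Delta)\subset O'\cup Q$, by transversality, because this curve has moved by only $O(\delta^2)$.

Let $K$ be the union of $\Delta$, $\partial\Delta'$, $\overline Q$, the new lakes, the non-terminal new lanes and, in case (Link), the arc $e$. Then $g(\partial K)\subset O'\cup Q$.

The critical points of $g$ in $\Delta$ have values close to critical values of $R$. Those lie in the interiors of the old lakes or of the sets $B_j(X)$, which were fixed before $g$ was constructed. Also $g(K\setminus\Delta)\subset O'$. So all critical values of $g|_K$ lie in $O'$.

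We now verify (∗) for $T_l'$. Put $B=T_l'$, or $B=T_i'\cup e$ in case (Link) with $l=i$. By (5)–(7), a component of $A_l$ that meets $T_l'$ lies in $V_l$ and meets $B$ in exactly one component of $T_l'\cap\Delta$. In case (Link) we have $q\notin V_i$, so the component of $A_i$ containing $q$ meets $B$ only at $q$.

Take the closure of the part of $\overline Q\cup\partial\Delta'$ outside the new lakes and lanes. Cut it across each edge of $\Gamma$ and each arc of $\partial\Delta'$, removing a short open portion that is mapped outside the lakes. Call the result $M$. Its finitely many components are full and avoid $\Delta\cup e$, and each meets $B$ in a connected set or not at all.

By (T2), the set $A_l\cup M\cup B$ is full. It is a subset of $K$ that contains $K\cap g^{-1}(T_l')$ and no pole of $g$. This proves (∗).

Lemma 3 now gives a rational map $R_1$, close to $g$ near $K$. It satisfies every requirement except possibly (C5). Its critical values lie in $O'\cup Q$, and $R_1(\overline Q)\subset O'$. After adding a small constant, none of its critical values lies on the boundary of a lake or lane.

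### Step 8. Absorbing the remaining critical values

Let $v_1,\dots,v_s$ be the critical values of $R_1$ outside $O'$. Choose disjoint sets $J_t\subset Q\setminus\bigcup T_l'$, each consisting of a small disc about $v_t$ and an arc joining that disc to a lane. Choose disjoint thin open neighbourhoods $Q_t$ of the $J_t$, with closures in $Q\setminus\bigcup T_l'$. Each $Q_t$ meets the lanes only in a half-disc at the foot of its arc.

Let $K'$ be a very large round disc from which the sets $Q_t\setminus(J_t\cup\text{lanes})$ have been removed. Define a new $g$ as $R_1$ near the lanes and near $K'\setminus\bigcup Q_t$. Extend it over the $J_t$ so that each lane, together with its attached sets $J_t$, is embedded in the interior of the next lane, with non-zero derivative. Apply Lemma 2.

Then $g(\partial K')\subset O'$. The critical values of $g|_{K'}$ lie in the union $O''$ of $O'$ and the open discs about the $v_t$.

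To check (∗), note that each bounded complementary component of $K'$ contains a point, near a lane, that $R_1$ maps outside the lakes. By (C6) for $R_1$, these points, $\infty$ and the poles can be joined by paths whose $R_1$-images avoid $T_l'$. These paths avoid $K'\cap g^{-1}(T_l')$, because $g$ is close to $R_1$ on $K'\setminus\bigcup J_t$ and maps the $J_t$ into lanes.

Let $R'$ be a close approximant given by Lemma 3 for $K'$ and $O''$. Enlarge the lanes by sufficiently thin neighbourhoods of the $J_t$. Now (C5) and (C6) hold, and all the properties obtained in Step 6 persist. This proves Proposition 4. ∎

## 5. Proof of Theorem 1

### Construction

List the pairs $(z,i)$, where $z$ has rational coordinates and $i\le\kappa$ is a positive integer, so that each pair occurs infinitely often. Start with configuration (1), and treat the pairs in turn.

For each pair, first apply (Grow), adding a lake if there are fewer than $\kappa$. If now $z\in\Delta$, $i\le N$ and $R(z)\in\operatorname{int}T_i$, make $z$ linked by at most two further applications of Proposition 4.

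Index the resulting configurations by $\nu$. If the errors decrease fast enough, then $R_\nu$ converges locally uniformly in $\mathbb C$ to a meromorphic function $f$ with the following properties for every $\nu\ge1$.

**(a)** $f(T_l^\nu)\subset\operatorname{int}T_l^\nu$, and $f(S_j^\nu\cap\Delta_\nu)\subset\operatorname{int}S_{j+1}^\nu$ for each non-terminal lane.

**(b)** $f(\partial\Delta_\nu)\subset\bigcup_l\operatorname{int}T_l^\nu\cup\{|w|>e^{r_\nu}\}$.

**(c)** The critical points of $f$ in $\operatorname{int}\Delta_\nu$ have values in $O_\nu$.

**(d)** The linking path obtained at stage $\nu$, if there is one, is mapped by $f$ into the corresponding lake.

Indeed, each of these conditions holds for $R_\nu$ and is open under uniform approximation on $\Delta_\nu\cup\bigcup_l T_l^\nu$. For (c), use Hurwitz's theorem in the interior and (b) near the boundary.

By (a) and the Schwarz lemma, the increasing discs $T_l^\nu$ all lie in the immediate basin $U_l$ of one attracting fixed point. Different lakes are disjoint, so the $U_l$ are distinct Fatou components.

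### Each $U_i$ is completely invariant

Let $U'$ be a component of $f^{-1}(U_i)$. By Bolsch's theorem [7, Theorem 1], $f(U')$ omits at most two points of $U_i$. So $U'$ contains a point $z$ with rational coordinates such that $f(z)\in\operatorname{int}T_i^{\nu_0}$ for some $\nu_0$.

For all large $\nu$ we then have $z\in\Delta_\nu$ and $R_\nu(z)\in\operatorname{int}T_i^\nu$. Hence $z$ is linked at some stage. By (d), a path in $f^{-1}(U_i)$ joins $z$ to $U_i$, so $U'=U_i$.

Thus $f$ has at least $\kappa\ge3$ completely invariant domains. In particular, $f$ is not rational.

### There are no others

Suppose that $W$ is another completely invariant domain. By Picard's theorem, $f$ is not injective on $W$, so $W$ is not a rotation domain. By the classification of periodic Fatou components [3, Theorem 6], either $W$ is an attracting or parabolic basin of a fixed point $p\in\mathbb C$, or $f^n\to\infty$ on $W$.

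In the first case, choose $\nu\ge1$ with $p\in\operatorname{int}\Delta_\nu$. The point $p$ lies in no lake and, by (a), in no lane. So it lies in a component $V$ of $\widehat{\mathbb C}\setminus\overline{O_\nu}$. This component is simply connected, because $\overline{O_\nu}$ is connected.

By (a) and (b), $f(\partial V)\subset O_\nu$, which is disjoint from $\overline V$. Hence the component of $f^{-1}(V)$ containing $p$ is relatively compact in $V$. By (c), it is mapped conformally onto $V$. The Schwarz lemma gives $|f'(p)|>1$, a contradiction.

In the second case, join a point $w_0\in W$ to $f(w_0)$ by a path in $W$. The union $\Gamma$ of the forward images of this path is connected and unbounded. By the Schwarz–Pick lemma, the hyperbolic distance in $W$ between $w$ and $f(w)$ is bounded for $w\in\Gamma$. As recalled in the introduction, $W$ is simply connected. Fix $\zeta\in\mathbb C\setminus W$. Koebe's theorem then gives a constant $C$ such that
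$$|f(w)-\zeta|\le C|w-\zeta|\qquad(w\in\Gamma).$$
For large $\nu$, the set $\Gamma$ meets $\partial\Delta_\nu$ at some point $w_\nu$. The point $f(w_\nu)\in W$ lies in no lake, so (b) gives $|f(w_\nu)|>e^{r_\nu}$. This contradicts the linear bound as $r_\nu\to\infty$.

Hence $f$ has exactly $\kappa$ completely invariant domains. ∎
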